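\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\naturals}{{\mathbb N}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ee}{{\rm e}}
\newcommand{\rnew}{\rho_{\rm new}}
\newcommand{\Edir}{E^{\rm dir}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tangled}{Tangled}
\DeclareMathOperator{\Dense}{Dense}

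\begin{document}

\title[Tangles and the Alon Bound]
{Tangles and the Alon Bound: Sharp Estimates for Base Graphs of Any Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C80, 05C50}

\begin{abstract}
Friedman and Kohler showed that a random degree $n$ cover of a fixed regular
Ramanujan graph violates the Alon bound only when it contains a tangle, up to
an event less likely than any given power of $n$.

We prove a stronger statement for every connected base graph, with constants
that depend only on its maximum degree. Thus the base may be irregular, and
arbitrarily large compared with $n$. We show that (1) the probability of a
large new eigenvalue without a tangle having at most $s$ vertices per fibre is
at most $(s/n)^{cs}$, which is optimal up to $c$ for all $s$ from a constant to a
constant times $n$; (2) the probability of a large new eigenvalue has
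corresponding upper and lower bounds in terms of packings of tangles over the
base; and (3) for every $n\ge2$, random covers of a regular graph with $m$
vertices satisfy the Alon bound with high probability once its girth is a large
multiple of $\log\log m$. The proofs use switchings rather than traces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B$ be a finite graph whose universal cover has spectral radius $\rho$.
The relativized Alon conjecture \cite{Fri03} says that the new eigenvalues of a
random cover $G\to B$ of large degree $n$ are, with high probability, at most
$\rho+\epsilon$ in absolute value. It was proved for bouquets in
\cite{Fri08}, for regular $B$ in \cite{FK5,Bor}, and for all $B$ in \cite{BC}.

The bound can fail because $G$ contains a {\em tangle}, a small subgraph with a
large eigenvalue. The main theorem of Friedman and Kohler in \cite{FK6} is
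that, for a fixed regular Ramanujan $B$, nothing else contributes at any
polynomial scale. In their terminology the {\em algebraic power},
$\tau_{\rm alg}$, is $+\infty$, and they conjecture this for all $B$.
Since then Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} have found the
order of the whole tail of the second eigenvalue for bouquets in the permutation
model. Parraud \cite{Par} has extended this ``staircase'' to polynomials in
random permutations with non-negative coefficients, which includes covers of
any fixed $B$. These are the results closest to ours. In all of them $B$ is
fixed, and the probabilities are fixed powers of $n$.

In this article we remove both restrictions. Our constants depend only on
$\epsilon$ and the maximum degree of $B$, and no relation between $n$ and
$\#V_B$ is assumed. Moreover, we determine how unlikely a large new eigenvalue
becomes as larger and larger tangles are excluded, all the way from powers of
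$n$ down to $\ee^{-cn}$. The equality $\tau_{\rm alg}=+\infty$, for every regular
$B$, is the special case of a fixed base and tangles of bounded order.

Covers of large base graphs have been studied before. The bounds of
\cite{Oli,LSV,ABG} lose at least a constant factor in the eigenvalue, and the
sharp bounds of \cite{BvH} for growing bases need growing vertex degrees. For
$n=2$, Mohanty, O'Donnell and Paredes \cite{MOP} prove the Alon bound when $B$
is regular on $m$ vertices and its balls of some radius $\gg(\log\log m)^2$
contain at most one cycle. We lower this scale to $\log\log m$, for all
$n\ge2$, although under a girth hypothesis.

Our method is as follows. An eigenvector with a large new eigenvalue can be
cut down to an approximate eigenvector that either occupies a small part of
each fibre or is spread evenly over some fibres. The first kind gives a
tangle. For the second kind, we delete a few pairs of edges of $G$. The vector
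can then be nearly recovered from the remaining graph and a short message, and
it predicts how the deleted pairs were connected. Since these connections are
fair coin tosses, this is exponentially unlikely. Finally, the dependence on
$\#V_B$ disappears because any part of $B$ that could carry the second kind of
vector is far more likely to carry a tangle.

Several ingredients are borrowed. Treating the small and large entries of a
vector separately goes back to Kahn and Szemer\'edi \cite{FKS}, and our cutoffs
are a form of IMS localization \cite{CFKS}. The short message comes from
Maurey's sampling argument \cite{Pis}. The edge variables of
Lemma~\ref{le_identity} are those that relate adjacency and non-backtracking
eigenvectors \cite{Ana,BC}. Backhausz and Szegedy \cite{BS} used entropy to
study almost eigenvectors of random regular graphs, in a different way. We do
not use any earlier proof of the Alon conjecture.

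We do not treat eigenvalues in gaps of the spectrum of the universal cover,
and our constants depend very poorly on $\epsilon$ and the maximum degree. For
bounded $n$ we obtain a nontrivial result only when the girth of $B$ exceeds a
constant; we do not know whether this is necessary.

Section~\ref{se_defs} fixes the terminology, and Section~\ref{se_main} states
the results. Section~\ref{se_flat} contains the deterministic reductions,
Section~\ref{se_count} the counting arguments, and Section~\ref{se_switch} the
switching argument. We combine them in Section~\ref{se_proof}. The bounds in
terms of packings are proved in Section~\ref{se_match}, and the result on girth
in Section~\ref{se_girth}.

\section{Review of the Main Definitions}\label{se_defs}

\subsection{Basic Notation and Conventions}

Throughout, $d\ge3$, $D=d+1$, and $0<\epsilon<1$. The base $B$ is a finite
connected graph with $m$ vertices and maximum degree at most $d$. Its universal
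covering tree is $T$, and $\rho=\|A_T\|$. {\em Unless we say otherwise, the
positive constants $c,C$ depend only on $d$ and $\epsilon$}; they may change from
line to line. Vectors are real, and $\|\cdot\|$ is the $\ell^2$ or operator norm.

Graphs are as in \cite{FK6}. Each directed edge $e\colon u\to v$ has a reverse
$\bar e$. We allow multiple edges, whole-loops ($u=v$, $\bar e\ne e$), and
half-loops ($\bar e=e$). For the girth, either kind of loop is a cycle of
length one. We write $A_S$ for the adjacency matrix of $S$, $\lambda_1(S)$ for
its norm, $\mu_1(S)$ for the Perron eigenvalue of the Hashimoto
(non-backtracking) matrix, and $S[U]$ for an induced subgraph. The {\em order}
of $S$ is $\ord(S)=\#E_S-\#V_S$. If $S$ is connected and $\ord(S)\ge0$, then no
subgraph of $S$ has larger order, since adding an edge that meets a subgraph
cannot lower its order.

A nonempty set of vertices is {\em $L$-linked} if any two of its points are
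joined by a sequence of its points with consecutive distances at most $L$. A
ball of radius $L$ has at most $D^L$ vertices. By walking around a spanning
tree we see that
\begin{equation}\label{eq_linked}
\text{a given vertex lies in at most $D^{2Lk}$ $L$-linked sets of size $k$.}
\end{equation}

\subsection{The Basic Models}

A cover $G$ of degree $n\ge2$ has vertex set $V_B\times[n]$ and is given by
permutations $\sigma(e)$ with $\sigma(\bar e)=\sigma(e)^{-1}$. In a {\em basic
model} $\cC_n(B)$ these are independent for distinct edges. For a half-loop,
$\sigma(e)$ is a uniform perfect matching if $n$ is even, and a uniform
involution with one fixed point if $n$ is odd; we view the latter as a perfect
matching of $n+1$ points. For a whole-loop, $\sigma(e)$ is either a uniform
permutation or a uniform full cycle. For other edges it is a uniform
permutation. Probabilities refer to $G\in\cC_n(B)$, for an arbitrary basic
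model. These models are invariant under relabelling each fibre.

Suppose we prescribe $k\le n/4$ edges of $G$ over one edge of $B$. The
probability that all are present is either zero or
\begin{equation}\label{eq_edges}
p_1p_2\cdots p_k,\qquad 1/n\le p_i\le 2/n .
\end{equation}
Here $1/p_i$ is $n-i+1$, $n-i$, $n-2i+1$ or $n-2i+2$ for, respectively,
permutations, full cycles, and involutions with $n$ even or odd.

For a vector $f$ on $V_G$, let $f_v$ be its restriction to the fibre over $v$.
We call $f$ {\em new} if each $f_v$ sums to zero. The projection onto new
vectors commutes with $A_G$, and $\rnew(G)$ denotes the norm of $A_G$ on new
vectors. A vector or subgraph {\em lies over} $W\subset V_B$ if it is supported
in $W\times[n]$. If $f$ lies over $W$ and $S\subset G$, then applying
Cauchy--Schwarz over each edge of $B$ gives
\begin{equation}\label{eq_push}
|\langle f,A_Sf\rangle|\le\lambda_1(B[W])\,\|f\|^2 .
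\end{equation}
For $f\ne0$ on a graph with adjacency matrix $A$, we put
$\res_\lambda(f)=\|(\lambda-A)f\|/\|f\|$.

\subsection{Tangles}

\begin{definition}
Let $x\ge\rho$. An {\em $x$-tangle} is a connected subgraph $S$ of a cover of
$B$ with $\lambda_1(S)>x$. The {\em width} of a subgraph or vertex set is the
largest number of its vertices in one fibre. We write $\Tangled(x,s)$ for the
event that $G$ contains an $x$-tangle of width at most $s$. A graph with a map
to $B$ {\em occurs} if $G$ contains a copy of it, compatible with this map,
with positive probability.
\end{definition}

Tangles of small width force large new eigenvalues. Indeed, if $S\subset G$
has width $s$, then the part of its unit Perron vector that is constant on
fibres has squared norm at most $s/n$. Hence
\begin{equation}\label{eq_converse}
\rnew(G)\ge\lambda_1(S)-ds/n .
\end{equation}
Friedman and Kohler measure tangles by $\mu_1$. We compare the two notions with
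the following standard consequence of the Ihara formula.

\begin{lemma}\label{le_ihara}
Let $S$ be connected, of maximum degree at most $d$, and let $\nu>1$. If
$\lambda_1(S)\ge\nu+(d-1)/\nu$, then $\mu_1(S)\ge\nu$.
\end{lemma}
\begin{proof}
Consider the matrix $\mu^2-\mu A_S+\deg_S-1$. It is positive definite for large
$\mu$, but not for $\mu=\nu$, as the Perron vector shows. So it has a null
vector $\phi$ for some $\mu\ge\nu$. Then
$(e\colon u\to v)\mapsto\mu\phi(v)-\phi(u)$ is an eigenvector of the Hashimoto
matrix with eigenvalue $\mu$; it is nonzero because $\mu^2\ne1$.
\end{proof}

\section{The Main Theorems}\label{se_main}

\subsection{The Results of Friedman and Kohler}

Let $B$ be fixed and $d$-regular, and let $\sqrt{d-1}<\nu<d-1$. Count the new
eigenvalues of absolute value above $\nu+(d-1)/\nu+\epsilon$, but only when $G$
has no connected subgraph of order less than $r$ with $\mu_1\ge\nu$. For small
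$\epsilon$ the expected count is of order $n^{-\tau_{\rm alg}(\nu,r)}$, where
the exponent $+\infty$ means decay faster than all powers. The algebraic power
$\tau_{\rm alg}$ is the supremum of these exponents. The tangle power
$\tau_{\rm tang}$ is the least order of a graph that occurs for all large $n$
in the model and has $\mu_1>\sqrt{d-1}$.

\begin{theorem}[{\cite[Theorems 3.5 and 3.7]{FK6}}]\label{th_FK}
Fix a basic model over a $d$-regular $B$. If $\tau_{\rm alg}=+\infty$, then for
all small $\epsilon>0$ the probability that $\rnew(G)>\rho+\epsilon$ is of order
$n^{-\tau_{\rm tang}}$. If $B$ is Ramanujan, then $\tau_{\rm alg}=+\infty$.
\end{theorem}

\subsection{The Main Result}

\begin{theorem}\label{th_main}
There are $c>0$ and $s_0\in\naturals$, depending only on $d$ and $\epsilon$, such that for
every $B$, every basic model, every $x\ge\rho$, and all $s_0\le s\le n/2$,
$$
\Prob\bigl[\rnew(G)>x+\epsilon\ \text{ and not }\Tangled(x,s)\bigr]
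\le (s/n)^{cs}\,\Prob\bigl[\Tangled(x,s)\bigr].
$$
\end{theorem}

The number of vertices of $B$ does not appear, and the error is small even
relative to the probability of a tangle. In particular, by \eqref{eq_converse},
for $s_0\le s\le\epsilon n/d$ we have
$$
\Prob[\Tangled(x+2\epsilon,s)]\le\Prob[\rnew(G)>x+\epsilon]
\le\bigl(1+(s/n)^{cs}\bigr)\Prob[\Tangled(x,s)] .
$$
For $s$ proportional to $n$ the error is exponentially small. The next result
shows that the exponent $s\log(n/s)$ cannot be improved at any scale.

\begin{proposition}\label{pr_sharp}
Let $B$ have no half-loops and satisfy $\lambda_1(B)>\rho+2\epsilon$, let all
$\sigma(e)$ be uniform permutations, and let $x=\rho+\epsilon$. There is
$C_B=C_B(\epsilon)$ such that, for $C_B\le s\le n/C_B$, the left-hand side in
Theorem~\ref{th_main} is at least $(s/n)^{C_Bs}$.
\end{proposition}

If tangles are excluded by order, as in \cite{FK6}, then the exponent is
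explicit.

\begin{theorem}\label{th_order}
There is $C=C(d,\epsilon)$ such that for every $B$, every basic model, every
$x\ge\rho$, and all $n$ and $r\in\naturals$,
$$
\Prob\bigl[\rnew(G)>x+\epsilon\ \text{ and $G$ has no $x$-tangle of order}<r\bigr]
\le m\,(Cr/n)^r .
$$
\end{theorem}

\begin{corollary}
In every basic model over a $d$-regular graph,
$\tau_{\rm alg}(\nu,r)\ge r-1$. Hence $\tau_{\rm alg}=+\infty$, and the
conclusions of Theorem~\ref{th_FK} hold without the Ramanujan hypothesis.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{th_order} with $x=\nu+(d-1)/\nu$. Every $x$-tangle has
$\mu_1\ge\nu$ by Lemma~\ref{le_ihara}, and $G$ has only $mn$ eigenvalues.
\end{proof}

\subsection{Results on the Probability of a Large New Eigenvalue}

When $B$ is large, the least order of a tangle no longer determines this
probability: there may be many more places for tangles of higher order. Let
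$N_r(x)$ be the largest number of occurring $x$-tangles, each of order at most
$r$, whose images in $B$ are pairwise vertex-disjoint. Thus $N_r(x)\le m$.

\begin{theorem}\label{th_match}
There is $C=C(d,\epsilon)$ such that for every $B$, every basic model, every
$x\ge\rho$, and all $n\ge C$,
\begin{align*}
\Prob[\rnew(G)>x+\epsilon]&\le\sup_{r\ge1}N_r(x)\,(C/n)^r,\\
\Prob[\rnew(G)>x]&\ge\frac12\min\Bigl(1,\ \sup_{r\ge1}N_r(x+\epsilon)\,(Cn)^{-r}\Bigr).
\end{align*}
\end{theorem}

So the tail of $\rnew(G)$ is determined for all $B$, up to a shift of $x$ by
$\epsilon$ and a constant factor in $n$. For fixed $B$ and large $n$, each
supremum is attained at its first nonzero term, and one recovers a staircase as
in \cite{CGTV,Par}.

Friedman and Kohler show that $\tau_{\rm tang}$ tends to infinity with the girth
of $B$, without a rate. Our last theorem gives a rate for the probability, and
holds for covers of every degree.

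\begin{theorem}\label{th_girth}
There are $g_0$ and $c>0$, depending only on $d$ and $\epsilon$, with the following
property. Let $B$ have girth $g\ge g_0$, let $x\ge\rho$, and suppose that every
subgraph $S\subset B$ with $\lambda_1(S)>x$ has at least $r\ge1$ vertices. Then for
all $n\ge2$,
$$
\Prob[\rnew(G)>x+\epsilon]\le m\,n^{-cr}.
$$
If $B$ is $d$-regular and $x=2\sqrt{d-1}$, one may take $r=(d-1)^{(g-2)/4}$.
\end{theorem}

Hence the Alon bound holds with high probability along any sequence of
$d$-regular $B$ and $n\ge2$ for which both $g$ and $g-4\log_{d-1}\log_nm$ tend
to infinity.

\section{Flat Vectors and Dense Tangles}\label{se_flat}

This section is deterministic. A map of graphs is {\em \'etale} if it is
injective on the edges leaving each vertex. Examples are an identity map, and
the map to $B$ from a subgraph of a cover.

\subsection{Almost Equal Fibre Norms}

\begin{lemma}\label{le_flat}
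For $0<\eta<1$ there is $K=K(d,\eta)$ such that the following holds. Let $S\to X$
be an \'etale map of finite graphs, with $X$ connected of maximum degree at most
$d$. Let $|\lambda|\le d$, and let $f$ be a vector on $S$ with
$\res_\lambda(f)\le\eta$. Then there is a $2$-linked $W\subset V_X$ such that
$0<\|f_u\|^2\le K\|f_v\|^2$ for all $u,v\in W$, and the restriction $f'$ of $f$
to the fibres over $W$ has $\res_\lambda(f')\le3\eta$.
\end{lemma}
\begin{proof}
Put $\psi(v)=\max_u(2d)^{-{\rm dist}(u,v)}\|f_u\|$. Then $\psi(v)\ge\|f_v\|$,
the function $\log\psi$ changes by at most $\log(2d)$ along an edge, and
$$
\sum_v\psi(v)^2\le\|f\|^2\sum_{i\ge0}d^i(2d)^{-2i}\le2\|f\|^2 .
$$
Let $\gamma=\eta/(8d)$, and obtain $f^\circ$ from $f$ by setting to zero each
$f_v$ with $\|f_v\|<\gamma\psi(v)$. Then $\|f-f^\circ\|\le\sqrt2\gamma\|f\|$.
Since $\|\lambda-A_S\|\le2d$, it follows that $\res_\lambda(f^\circ)\le2\eta$.

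Let $L=2d^2\log(2d)/\eta^2$. For real $z$, let $P_z$ be the restriction to the
fibres over $W_z=\{v: z\le\log\psi(v)\le z+L\}$. For any vector $h$ we have
$\int\|P_zh\|^2dz=L\|h\|^2$. Since the map is \'etale,
$$
\|[A_S,P_z]f^\circ\|^2\le d\sum\|f^\circ_v\|^2,
$$
where the sum is over the directed edges $u\to v$ of $X$ with exactly one end in
$W_z$. A given edge has this property for a set of $z$ of measure at most
$2\log(2d)$. Hence $\int\|[A_S,P_z]f^\circ\|^2dz\le\eta^2L\|f^\circ\|^2$, and
Minkowski's inequality gives
$$
\int\|(\lambda-A_S)P_zf^\circ\|^2dz\le9\eta^2\int\|P_zf^\circ\|^2dz .
$$
So for some $z$ the vector $P_zf^\circ$ is nonzero, with residual at most
$3\eta$. Its nonzero fibres have norms in $[\gamma\ee^z,\ee^{z+L}]$. Split it
according to the maximal $2$-linked subsets of its support in $X$. The images
of the pieces under $\lambda-A_S$ have disjoint supports, so one piece has
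residual at most $3\eta$. Take $K=\ee^{2L}/\gamma^2$.
\end{proof}

\subsection{A Dichotomy for New Eigenvalues}

\begin{lemma}\label{le_dichotomy}
For $\eta,\delta\in(0,1)$ there is $K=K(d,\eta,\delta)$ such that, if $\lambda$ is a
new eigenvalue of a degree $n$ cover $G$ of $B$, then either
\begin{enumerate}
\item $G$ has a subgraph $S$ of width at most $\delta n$ with
$\lambda_1(S)\ge|\lambda|-\eta$; or
\item there are a $2$-linked $W\subset V_B$ and a new vector $f$ over $W$ with
$\|f\|_\infty\le1$, $\|f\|^2\ge n(\#W)/K$, and $\res_\lambda(f)\le\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta_1=\eta/8$, and apply Lemma~\ref{le_flat} to a new eigenvector and the
map $G\to B$. After scaling we get a new vector $h$ over a $2$-linked $W$, with
$\res_\lambda(h)\le3\eta_1$ and $n/K_1\le\|h_v\|^2\le n$ for $v\in W$; here
$K_1=K(d,\eta_1)$.

Let $I=\lceil d^2/\eta_1^2\rceil$ and $M^2=D^I/\delta$. Let $U_i$ be the set of
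vertices of $G$ within distance $i$ of $\{y:|h(y)|>M\}$. For $i\le I$ its width
is at most $D^in/M^2\le\delta n$. The edge boundaries of the $U_i$ are
disjoint, so $\sum_i\|[A_G,\II_{U_i}]h\|^2\le d^2\|h\|^2$. Thus some $U=U_i$
with $i<I$ has $\|[A_G,\II_U]h\|\le\eta_1\|h\|$. Both $h'=\II_Uh$ and
$h''=h-h'$ then have images under $\lambda-A_G$ of norm at most $4\eta_1\|h\|$.

If $\|h'\|\ge\|h\|/2$, then $\res_\lambda(h')\le\eta$, and (1) holds with
$S=G[U]$. Otherwise let $P$ be the projection onto new vectors. Then
$Ph''=h-Ph'$ has norm at least $\|h\|/2$, residual at most $\eta$, and entries
bounded by $2M$. So (2) holds with $f=Ph''/(2M)$ and $K=16M^2K_1$.
\end{proof}

\subsection{Every Tangle Contains a Dense One}

\begin{lemma}\label{le_dense}
There is $\theta=\theta(d,\epsilon)\in(0,1)$ such that the following holds. Let
$x\ge\rho$ and let $S_0$ be an $(x+\epsilon)$-tangle. Then there are a
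$2$-linked $W$ in the image of $S_0$, a positive integer $t$ at most the width
of $S_0$, and a subgraph $S\subset S_0$ over $W$ of width at most $t$, such that
$$
\theta t(\#W)\le\ord(S)\le\ord(S_0),
$$
and some component of $S$ is an $x$-tangle of order at most $\ord(S)$.
\end{lemma}
\begin{proof}
First, a connected subgraph $F$ of a cover with $\ord(F)\le0$ has
$\lambda_1(F)\le\rho$. Indeed, its universal cover embeds in $T$, and is either
$F$ itself, a double cover (if $F$ has a half-loop), or an infinite cyclic
cover. In each case the lifted Perron vector, truncated to a long stretch if
necessary, has Rayleigh quotient arbitrarily close to $\lambda_1(F)$. In
particular, tangles have positive order.

Apply Lemma~\ref{le_flat} to the Perron vector of $S_0$, first for the identity
map with $\eta=\epsilon/18$, and then for $S_0\to B$ with $\eta=\epsilon/6$. We
get $W$ and a non-negative vector $f$ over $W$ with
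$$
\langle f,A_{S_0}f\rangle>(x+\epsilon/2)\|f\|^2 .
$$
After scaling, $1/K\le f^2\le1$ on $U=\supp f$, and the squared fibre norms over
$W$ agree within a factor $K=K(d,\epsilon)$. If $t$ is the width of $U$, then
$\|f\|^2\ge t(\#W)/K^2$.

Let $S$ be the union of the components of $S_0[U]$ of positive order. One of
them is an $x$-tangle. Deleting $\ord(S)$ suitable edges from $S_0[U]$ leaves
only components of order at most $0$, and each deletion lowers the quadratic
form at $f$ by at most $2$. Hence $2\ord(S)\ge(\epsilon/2)\|f\|^2$, and we take
$\theta=\epsilon/(4K^2)$.
\end{proof}

\section{The Counting Arguments}\label{se_count}

\subsection{An Upper Bound}

Let $\Dense(W,t,j)$ be the event that $G$ has a subgraph over $W$ of width at
most $t$ and order at least $j$.

\begin{lemma}\label{le_first}
Let $C_0=\exp(4^d)$. For $1\le t\le n/4$ and real $j>0$,
$$
\Prob[\Dense(W,t,j)]\le C_0^{t(\#W)}(t/n)^j .
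$$
\end{lemma}
\begin{proof}
Fix the vertex set $U$ of the subgraph. To specify its edges, orient them,
choose their tails and images in $B$ in at most $2^{d(\#U)}$ ways, and choose
each head in at most $t$ ways. The number of edges is between $\#U+j$ and
$d(\#U)$, and at most $t$ of them lie over any edge of $B$. By
\eqref{eq_edges}, $U$ contributes at most $4^{d(\#U)}(t/n)^{\#U+j}$. The sum
over all $U\subset W\times[n]$ is $(t/n)^j(1+4^dt/n)^{n(\#W)}$.
\end{proof}

\subsection{Two Lower Bounds}

\begin{lemma}\label{le_plant}
Let $J\le n/4$ be a positive even integer. With probability at least $n^{-dJ(\#W)}$, the
graph $G$ has a subgraph $S$ over $W$ of width at most $J$ with
$\lambda_1(S)\ge\lambda_1(B[W])-d/J$.
\end{lemma}
\begin{proof}
We prescribe edges on $W\times[J]$ over each edge of $B[W]$. Use the identity
over a non-loop, $(1\,2)(3\,4)\cdots(J-1\ J)$ over a half-loop, and
$i\mapsto i+1$ for $i<J$ over a whole-loop. This is possible in every basic
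model, so \eqref{eq_edges} gives the probability. The lifted Perron vector of
$B[W]$ has Rayleigh quotient at least $(1-1/J)\lambda_1(B[W])$.
\end{proof}

\begin{lemma}\label{le_second}
Let $S$ be an occurring tangle of width at most $s\le n/8$. Then $G$ contains a
copy of $S$ with probability at least
$\bigl(2^{d+1}(s+1)\bigr)^{-\#V_S}n^{-\ord(S)}$.
\end{lemma}
\begin{proof}
A {\em placement} is an injection $V_S\to V_B\times[n]$ that respects fibres.
Let $X$ count the placements for which all edges of $S$ are present in $G$. By
symmetry and \eqref{eq_edges}, $\EE X\ge2^{-\#V_S}n^{-\ord(S)}$.

Condition on one placement $\varphi$ being present. For another placement, let
$F\subset S$ consist of the vertices and edges it sends into the image of
$\varphi$. There are at most $(s+1)^{\#V_S}$ choices for $F$ and the placement
of its vertices. The other vertices can be placed in at most
$n^{\#V_S-\#V_F}$ ways, and the other edges are present with conditional
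probability at most $(2/n)^{\#E_S-\#E_F}$. Since $\ord(F)\le\ord(S)$, we get
$\EE[X\mid\varphi]\le(2^d(s+1))^{\#V_S}$. Finally,
$\Prob[X>0]=\sum_\varphi\Prob[\varphi]\,\EE[1/X\mid\varphi]$, and Jensen's
inequality finishes the proof.
\end{proof}

\subsection{Short Cycles}

Given $\ell\in\naturals$, a vertex of $G$ is {\em good} if its ball of radius
$\ell$ induces a tree, and {\em bad} otherwise. Let $\bad(W)$ be the number of
bad vertices lying over the $\ell$-neighbourhood of $W$.

\begin{lemma}\label{le_bad}
In a basic model without full cycles, for $n$ large in terms of $d$ and $\ell$,
$$
\Prob\bigl[\bad(W)>n(\#W)/\ell^2\bigr]\le\ee^{-c_\ell n(\#W)},
\qquad c_\ell=c_\ell(d)>0 .
$$
\end{lemma}
\begin{proof}
A bad vertex lies in a connected subgraph of order $0$ with at most $2\ell+1$
edges. So \eqref{eq_edges} gives $\EE\bad(W)\le C_\ell(\#W)$, where $C_\ell$
depends on $d$ and $\ell$. The count depends on at most $C_\ell(\#W)$ of the
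$\sigma(e)$. It changes by at most $C_\ell$ when two edges of one permutation or
matching exchange endpoints. Exposing these $\sigma(e)$ one edge at a time
therefore gives a martingale with at most $C_\ell n(\#W)$ increments, each
bounded by $C_\ell$ (compare \cite[Theorem~2.19]{Wor}). Apply Azuma's inequality.
\end{proof}

\section{Flat New Vectors Are Exponentially Unlikely}\label{se_switch}

\begin{definition}
An {\em $(\eta,K)$-witness over $W\ne\emptyset$} is a new vector $f$ over $W$ with
$\|f\|_\infty\le1$ and $\|f\|^2\ge n(\#W)/K$, such that
$\res_\lambda(f)\le\eta$ for some $\lambda$ with $\rho+\epsilon\le|\lambda|\le d$.
\end{definition}

\begin{proposition}\label{pr_key}
There is $\eta=\eta(d,\epsilon)\in(0,\epsilon/4]$ such that for each $K$ there
are $c_1>0$, $\ell_0$ and $n_0$, depending only on $d,\epsilon,K$, for which the
following hold.
\begin{enumerate}
\item If $n\ge n_0$, then for each $W$ the probability that $G$ has an
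$(\eta,K)$-witness over $W$ is at most $\ee^{-c_1n(\#W)}$.
\item Let $\ell\ge\ell_0$ and $n\ge2$, and let $B$ have girth greater than
$2\ell+1$. If $Y\subset V_B$ and $\#Y\le D^{2\ell}k$, then the probability that
$G$ has an $(\eta,K)$-witness over some $W\subset Y$ of size $k$ is at most
$C\ee^{-c_1nk}$.
\end{enumerate}
\end{proposition}

Until the last subsection we fix $\lambda$ with $\rho+\epsilon\le|\lambda|\le d$.
All constants are uniform in $\lambda$.

\subsection{An Identity from the Universal Cover}

Let $R=(\lambda-A_T)^{-1}$. For a directed edge $e\colon u\to v$ of $T$, let
$T_e$ be the component containing $u$ after $e$ is deleted, and put
$$
\zeta_e=\bigl((\lambda-A_{T_e})^{-1}\bigr)_{uu},\qquad
\kappa_e=\kappa_{\bar e}=\frac{(R^2)_{uv}}{R_{uv}},\qquad
w_u=\frac{(R^2)_{uu}}{R_{uu}} .
$$
Since $T$ is bipartite, the terms of the Neumann series for an entry of $R$ have
one sign. So $|R_{uu}|\ge1/d$ and $R_{uv}\ge1/d^2$, whence
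$|\zeta_e|\le1/\epsilon$ and $|\kappa_e|,|w_u|\le d^2/\epsilon^2$. These
numbers depend only on the images of $e$ and $u$ in $B$, so they are defined on
every cover.

\begin{lemma}\label{le_identity}
Let $f$ be a vector on a finite cover $G$. For $e\colon y\to z$ put
$a(e)=f(y)-\zeta_ef(z)$. Then
$$
\frac12\sum_{e\in\Edir_G}\kappa_e\,a(e)\,a(\bar e)
=\|f\|^2-\langle wf,(\lambda-A_G)f\rangle .
$$
\end{lemma}
\begin{proof}
The resolvent identity for the deletion of $e\colon u\to v$ gives
$$
R_{uv}=\zeta_eR_{vv}=\zeta_{\bar e}R_{uu},\qquad R_{uu}=\zeta_e(1+R_{uv}).
$$
Hence $R_{uu}R_{vv}=R_{uv}(1+R_{uv})$ and
$\zeta_e\zeta_{\bar e}=R_{uv}/(1+R_{uv})$. Take the logarithmic derivative of the
first of these in $\lambda$, using $dR/d\lambda=-R^2$. This gives
$w_u+w_v=\kappa_e(1+\zeta_e\zeta_{\bar e})$. Also
$$
\sum_{e\colon u\to v}\kappa_e\zeta_{\bar e}=\frac{(A_TR^2)_{uu}}{R_{uu}}=\lambda w_u-1,
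$$
where the sum is over the edges leaving $u$. Now multiply
$$
a(e)a(\bar e)=(1+\zeta_e\zeta_{\bar e})f(y)f(z)-\zeta_{\bar e}f(y)^2-\zeta_ef(z)^2
$$
by $\kappa_e/2$ and sum. The result is
$\langle wf,A_Gf\rangle-\sum_y(\lambda w_y-1)f(y)^2$.
\end{proof}

\subsection{Two Test Functions}

For $\xi\in[-d,d]$ put
$$
q(\xi)=\frac{\lambda-\xi}{\max(\epsilon,|\lambda-\xi|)^2},\qquad
\chi(\xi)=1-(\lambda-\xi)q(\xi).
$$
Then $|q|\le1/\epsilon$ and $0\le\chi\le1$. On $[-\rho,\rho]$ we have
$q(\xi)=1/(\lambda-\xi)$ and $\chi=0$. Both functions are $C$-Lipschitz. By
Jackson's theorem \cite[Chapter~1]{Riv}, for each $i\in\naturals$ they are
within $C/i$, uniformly on $[-d,d]$, of polynomials $q_i,\chi_i$ of degree at
most $i$.

Let $A'$ be the adjacency matrix of $G$ with any set of edges deleted, and let
$y$ be good in $G$. The vector $\chi_\ell(A')\II_y$ can be computed in a
subgraph of $T$, whose spectrum lies in $[-\rho,\rho]$. Therefore
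\begin{equation}\label{eq_small}
\|\chi_\ell(A')\II_y\|\le C/\ell,\qquad \|\chi(A')\II_y\|\le C/\ell .
\end{equation}

\subsection{Random Switches}

In this subsection and the next, the model has no full cycles. Let
$0<\alpha<1$. For each edge of $B$ we make a {\em list} of directed edges of
$G$. If the edge is not a half-loop, fix a direction for it and list its $n$
lifts. For a half-loop, give independent uniform directions to the
$\lfloor n/2\rfloor$ non-loop edges above it, and list those. In our
applications every list has length $n'\ge2$.

In each list, independently, choose $\lfloor n'/2\rfloor$ disjoint pairs
uniformly at random. Keep each pair independently with probability
$\alpha(n'-1)/(2\lfloor n'/2\rfloor)\le\alpha$, and call the kept pairs
{\em switches}. Then:
\begin{itemize}
\item a given pair in a list is a switch with probability exactly $\alpha/n'$;
\item a given edge is in a switch with probability at most $\alpha$;
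\item two distinct edges are both in switches with probability at most
$\alpha^2$, plus $\alpha/n'$ if they belong to the same list.
\end{itemize}

Let $\cD$ be the set of edges in switches, taken in both directions. Let $G'$
be $G$ with these edges deleted, and let $A'=A_{G'}$. For a function $b$ on
$\cD$, with $\ell^2$ norm $\|b\|_\cD$, define
$$
Z(b)=\sum_{\text{switches }\{e,e'\}}
\kappa_e\,\bigl(b(e)-b(e')\bigr)\bigl(b(\bar e)-b(\bar e')\bigr).
$$
For a vector $\omega$ on $V_B\times[n]$ and $e\in\cD$ with tail $y$, let
$b_\omega(e)$ be the point of $[-1-1/\epsilon,1+1/\epsilon]$ nearest to
$(\chi(A')\omega)(y)$.

\begin{lemma}\label{le_null}
There is $C_2=C_2(d,\epsilon)$ such that for each deterministic $\omega$ and
each real $\beta$,
$$
\EE\exp\bigl(\beta Z(b_\omega)-C_2\beta^2\|b_\omega\|_\cD^2\bigr)\le1,
$$
where the expectation is over both $G$ and the switches.
\end{lemma}
\begin{proof}
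Condition on the set of tails of each list, on $G'$, and, for each switch, on
its list, its set of two tails, and its set of two heads. Each switch can be
reconnected in two ways, and all combinations are equally likely. The
conditioning determines $\chi(A')\omega$ and $\|b_\omega\|_\cD$. Exchanging the
heads of a switch changes the sign of its term in $Z(b_\omega)$. Thus
$Z(b_\omega)$ is a sum of independent signs with fixed coefficients. As
$b_\omega$ is bounded, the squares of these coefficients sum to at most
$C\|b_\omega\|_\cD^2$. Now use $\cosh\xi\le\ee^{\xi^2/2}$.
\end{proof}

\subsection{A Witness Predicts the Switches}

Let $Q=\ell^{3/2}$. Given $f$ with $\|f\|_\infty\le1$, define a sparse random
vector $\hat f$ as follows. Independently for each $y$, and independently of
the switches, let $\hat f(y)=Q\,{\rm sign}f(y)$ with probability $|f(y)|/Q$,
and let $\hat f(y)=0$ otherwise. Then $\hat f(y)$ has mean $f(y)$ and variance at
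most $Q|f(y)|$.

\begin{lemma}\label{le_predict}
There is $\alpha=\alpha(d,\epsilon)\in(0,\epsilon/4]$ such that the following
holds for every $K$ and all $\ell$ large in terms of $d,\epsilon,K$. Assume that
either $n$ is large in terms of $d,\epsilon,K$, or $B$ has girth greater than
$2\ell+1$. Fix a cover $G$, a set $W$ of size $k\ge1$ with $\bad(W)\le nk/\ell^2$,
and a new vector $f$ over $W$ with
$$
\|f\|_\infty\le1,\qquad\|f\|^2\ge nk/K,\qquad\res_\lambda(f)\le2\alpha .
$$
Then, taking expectations over the switches and $\hat f$,
$$
\EE Z(b_{\hat f})\ge\alpha\|f\|^2/2,\qquad
\EE\|b_{\hat f}\|_\cD^2\le C\alpha\|f\|^2 ,
$$
where $C$ does not depend on the choice of $\alpha$.
\end{lemma}
\begin{proof}
Let $a$ be as in Lemma~\ref{le_identity}. We have $|a(e)|\le1+1/\epsilon$ and
$\EE\|a\|_\cD^2\le C\alpha\|f\|^2$. We first estimate $\EE Z(a)$, and then show
that $b_{\hat f}$ is close to $a$. No constant $C$ in this proof depends on
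$\alpha$.

{\em Step 1: the mean of $Z(a)$.} Given the lists, a list of length $n'$
contributes
$$
\alpha\kappa\Bigl(\sum_ea(e)a(\bar e)-\frac{1}{n'}\Sigma\bar\Sigma\Bigr),
\qquad \Sigma=\sum_ea(e),\quad\bar\Sigma=\sum_ea(\bar e),
$$
where $e$ runs over the list and $\kappa$ is the common value of $\kappa_e$.
Over an edge that is not a half-loop, $\Sigma=0$ because $f$ is new. Over a
half-loop, newness gives $|\Sigma+\bar\Sigma|\le C$, and the random directions
give $\EE(\Sigma-\bar\Sigma)^2\le Cn'$; so $|\EE\Sigma\bar\Sigma|\le Cn'$. Only
the at most $dk$ half-loops at $W$ contribute, and above each of them at most one
edge of $G$ is unlisted. Hence Lemma~\ref{le_identity} gives
$$
\EE Z(a)\ge\alpha\bigl((1-C\alpha)\|f\|^2-Ck\bigr),
$$
where the term $Ck$ is absent if $B$ has no half-loops. Since
$k\le K\|f\|^2/n$, for small $\alpha$ either of our assumptions yields
\begin{equation}\label{eq_Za}
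\EE Z(a)\ge\tfrac34\alpha\|f\|^2 .
\end{equation}

{\em Step 2: recovering $f$ from $\hat f$.} Let $p<\ell$ be a positive integer, to be
chosen below. Put $\Delta=A_G-A'$ and $h=f-q_p(A')\Delta f$. By the definition of
$\chi$,
$$
\chi(A')\hat f-h=\chi(A')(\hat f-f)-q(A')(\lambda-A_G)f-(q-q_p)(A')\Delta f .
$$
By independence and \eqref{eq_small}, the first term has expected squared norm
at most
$$
Q\sum_{y\in W\times[n]}\EE\|\chi(A')\II_y\|^2
\le Q\bigl(Cnk/\ell^2+\bad(W)\bigr)\le Cnk/\sqrt\ell .
$$
The second has squared norm at most $C\alpha^2\|f\|^2$. For the third we use
$\EE\|\Delta f\|^2\le d^2\alpha\|f\|^2$. Altogether,
\begin{equation}\label{eq_h}
\EE\|\chi(A')\hat f-h\|^2\le C(\alpha+p^{-2})\,\alpha\|f\|^2+Cnk/\sqrt\ell .
\end{equation}

{\em Step 3: the values of $h$ at deleted edges.} Let $e\colon y\to z$ be in
$\cD$. Call $e$ {\em isolated} if $y$ is good and no other deleted edge has an
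endpoint within distance $p$ of $y$ in $G$. In this case the ball of radius $p$
about $y$ in $G'$ is that of $T_e$, and it does not contain $z$. On this ball
$\Delta f$ equals $f(z)\II_y$. So $h(y)=f(y)-q_p(A_{T_e})_{uu}f(z)$, where $u$ is
the root of $T_e$. Since $q(A_{T_e})_{uu}=\zeta_e$, we get
$$
|h(y)-a(e)|\le C|f(z)|/p .
$$
For any $e\in\cD$ we have $|h(y)-a(e)|\le Cf^*(y)$, where $f^*(y)$ is the norm
of $f$ on the ball of radius $p+1$ about $y$. Writing $C_p$ for constants that
also depend on $p$, we have $\|f^*\|^2\le C_p\|f\|^2$ and $\|f^*\|_\infty\le C_p$.
Moreover $f^*$ lies over the $\ell$-neighbourhood of $W$.

If $y$ is good, then $e$ is deleted but not isolated with probability at most
$C_p\alpha^2$. For large $n$ this is because $\alpha/n'\le\alpha^2$. For large
girth it is because distinct edges in the ball of radius $\ell$ about $y$ belong
to distinct lists. Therefore
\begin{equation}\label{eq_iso}
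\EE\sum_{(e\colon y\to z)\in\cD}|h(y)-a(e)|^2
\le(Cp^{-2}+C_p\alpha)\,\alpha\|f\|^2+C_p\bad(W).
\end{equation}

{\em Step 4: choice of parameters.} The truncation in the definition of
$b_{\hat f}(e)$ can only move a value closer to $a(e)$. Each vertex is the tail
of at most $d$ edges. So \eqref{eq_h} and \eqref{eq_iso} give
$$
\EE\|b_{\hat f}-a\|_\cD^2\le\gamma\,\alpha\|f\|^2,\qquad
\gamma=Cp^{-2}+C_p\alpha+\frac{C_pK}{\alpha\sqrt\ell}.
$$
Since $|Z(b)-Z(a)|\le C\|b-a\|_\cD(\|b-a\|_\cD+\|a\|_\cD)$, Cauchy--Schwarz gives
$$
\EE|Z(b_{\hat f})-Z(a)|\le C(\gamma+\sqrt\gamma)\,\alpha\|f\|^2 .
$$
Choose $p$ large, then $\alpha$ small, and then, given $K$, take $\ell$ large, so
that $\gamma\le1$ and $C(\gamma+\sqrt\gamma)\le1/4$. Both claims now follow,
using \eqref{eq_Za}.
\end{proof}

\subsection{Proof of Proposition~\ref{pr_key}}

Take $\eta=\alpha$. Assume first that the model has no full cycles, and that
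$\ell,n,B$ are as in Lemma~\ref{le_predict}. Let $\#Y\le D^{2\ell}k$. Fix
$\lambda$, and let $\mathcal E_\lambda$ be the event that $G$ admits $W\subset Y$ of
size $k$ and $f$ as in that lemma. For $\omega\in\{0,\pm Q\}^{Y\times[n]}$ put
$$
\Phi(\omega)=\beta Z(b_\omega)-C_2\beta^2\|b_\omega\|_\cD^2-\ell^{5/4}\,\#\supp\omega,
\qquad X=\sum_\omega\ee^{\Phi(\omega)} .
$$
By Lemma~\ref{le_null},
$$
\EE X\le\bigl(1+2\ee^{-\ell^{5/4}}\bigr)^{n(\#Y)}
\le\exp\bigl(2\ee^{-\ell^{5/4}}D^{2\ell}nk\bigr).
$$
On the other hand, fix $G\in\mathcal E_\lambda$ and its vector $f$. Then
$X\ge\ee^{\Phi(\hat f)}$ and $\EE\#\supp\hat f\le nk/Q$. If
$\beta=\beta(d,\epsilon)>0$ is small enough, Jensen's inequality and
Lemma~\ref{le_predict} give
$$
\log\EE[X\mid G]\ge\EE[\Phi(\hat f)\mid G]\ge\frac{\alpha\beta}{4K}\,nk-\ell^{-1/4}nk .
$$
By Markov's inequality, $\Prob[\mathcal E_\lambda]\le\exp(-\alpha\beta nk/(8K))$
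for all $\ell\ge\ell_0(d,\epsilon,K)$.

The admissible values of $\lambda$ have an $\alpha$-net of size at most $C$, and
every witness has residual at most $2\alpha$ at some point of this net. If the
girth exceeds $2\ell+1$, then $B$ has no loops and $G$ has no bad vertices, so
(2) follows. For (1), take $\ell=\ell_0$ and $Y=W$, and use Lemma~\ref{le_bad};
the factor $C$ is absorbed for large $n$.

Finally we allow full cycles in (1). The existence of a witness over $W$ depends
only on the $\sigma(e)$ with $e$ incident to $W$. The density of a uniform full
cycle with respect to a uniform permutation is at most $n$. So the probability
grows by a factor of at most $n^{d(\#W)}$, which is absorbed by halving $c_1$. \qed

\section{Proof of Theorems~\ref{th_main} and~\ref{th_order}}\label{se_proof}

\subsection{The Choice of Constants}

Let $\theta=\theta(d,\epsilon/4)$ be as in Lemma~\ref{le_dense}, and put
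$$
C_1=(D^4C_0)^{1/\theta},\qquad\delta=(\ee^2C_1)^{-2}.
$$
Take $\eta$ from Proposition~\ref{pr_key}, then $K=K(d,\eta,\delta)$ from
Lemma~\ref{le_dichotomy}, and then $c_1,n_0$ from Proposition~\ref{pr_key}. In
this section a witness is an $(\eta,K)$-witness.

Let $\#W=k$, $t\le\delta n$ and $j\ge\theta tk$. Lemma~\ref{le_first} gives
\begin{equation}\label{eq_dense}
D^{4k}\Prob[\Dense(W,t,j)]\le(C_1t/n)^j,
\qquad C_1t/n\le\ee^{-2}(t/n)^{1/2}.
\end{equation}
Since $(t/n)^t$ decreases for $t\le n/\ee$, for each $s\ge1$ we obtain
\begin{equation}\label{eq_sum}
D^{4k}\sum_{s\le t\le\delta n}\Prob[\Dense(W,t,\theta tk)]\le C(s/n)^{\theta sk/2}.
\end{equation}

\begin{lemma}\label{le_cover}
Let $x\ge\rho$ and $\rnew(G)>x+\epsilon$. Then there is a $2$-linked $W$ with
$\lambda_1(B[W])>x+\epsilon/2$ such that either
\begin{enumerate}
\item $G$ has a witness over $W$; or
\item for some $t\le\delta n$ and $j\ge\theta t(\#W)$, the event $\Dense(W,t,j)$ holds,
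and $G$ has an $x$-tangle of width at most $t$ and order at most $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{le_dichotomy}, recalling that $\eta\le\epsilon/4$. Its second
case gives a witness. Its first case gives an $(x+3\epsilon/4)$-tangle of width
at most $\delta n$, to which we apply Lemma~\ref{le_dense} with $x+\epsilon/2$
and $\epsilon/4$ in place of $x$ and $\epsilon$. In both cases the bound on
$\lambda_1(B[W])$ follows from \eqref{eq_push}.
\end{proof}

\subsection{Proof of Theorem~\ref{th_main}}

Let $\mathcal E$ be the event on the left-hand side. Let $\cW_k$ be the family of
$2$-linked sets $W$ of size $k$ with $\lambda_1(B[W])>x+\epsilon/2$. Put
$$
\phi=c_2\,s\log(n/s),\qquad c_2=\tfrac12\min(c_1,\theta/2).
$$
For $s\le n/2$ we have $\log n\le\log_2(2s)\log(n/s)$. So by taking $s_0$ large
we can make both $n$ and $\phi/\log n$ as large as we please.

On $\mathcal E$, case (2) of Lemma~\ref{le_cover} can only hold with $t>s$. By
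Proposition~\ref{pr_key} and \eqref{eq_sum}, a given $W\in\cW_k$ therefore
contributes at most
$$
\ee^{-c_1nk}+C(s/n)^{\theta sk/2}\le\ee^{-\phi k}
$$
to $\Prob[\mathcal E]$. Next fix an even $J\ge2d/\epsilon$, and take $s_0\ge2J$.
By Lemma~\ref{le_plant}, for each $W\in\cW_k$ there is an $x$-tangle of width at
most $s$ over $W$ with probability at least
$$
n^{-dJk}\ge\ee^{-\phi k/8}.
$$
These events are independent for disjoint sets $W$. There are two cases.

Suppose that $\#\cW_k\le\ee^{\phi k/2}$ for all $k$. If all the $\cW_k$ are
empty, so is $\mathcal E$. Otherwise let $k_0$ be least with
$\cW_{k_0}\ne\emptyset$. Then
$$
\Prob[\mathcal E]\le\sum_{k\ge k_0}\ee^{-\phi k/2}\le2\ee^{-\phi k_0/2}
\le\ee^{-\phi/8}\Prob[\Tangled(x,s)] .
$$

Suppose instead that $\#\cW_k>\ee^{\phi k/2}$ for some $k$. By
\eqref{eq_linked}, each member of $\cW_k$ meets at most
$kD^{4k}\le\ee^{\phi k/8}$ members. So $\cW_k$ contains at least
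$\ee^{3\phi k/8}$ disjoint sets. Hence $\Tangled(x,s)$ fails with probability at
most $\exp(-\ee^{\phi k/4})\le\ee^{-\phi/4}$, and again
$$
\Prob[\mathcal E]\le\ee^{-\phi/4}\le\ee^{-\phi/8}\Prob[\Tangled(x,s)].
$$
The theorem follows with $c=c_2/8$. \qed

\subsection{Proof of Theorem~\ref{th_order}}

By enlarging $C$ we may assume that $n$ is large. There are at most $mD^{4k}$
$2$-linked sets of size $k$. So case (1) of Lemma~\ref{le_cover} has probability
at most
$$
m\sum_{k\ge1}D^{4k}\ee^{-c_1nk}\le m\,\ee^{-c_1n/2}.
$$
This is at most $m(Cr/n)^r$ for $C\ge2/c_1$, because $(Cr/n)^r\ge\ee^{-n/C}$
for all $r$.

In case (2), if $G$ has no $x$-tangle of order less than $r$, then
$\Dense(W,t,j)$ holds with $j=\max(r,\theta tk)$, where $k=\#W$. Using
$C_1t/n\le\ee^{-2}$, $t\le j/\theta$ and $(j/r)^r\le\ee^{j-r}$, we get
$$
\Bigl(\frac{C_1t}{n}\Bigr)^j
\le\Bigl(\frac{C_1j}{\theta n}\Bigr)^r\ee^{-2(j-r)}
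\le\Bigl(\frac{\ee C_1r}{\theta n}\Bigr)^r\ee^{-\theta tk}.
$$
Since $\sum_{t,k\ge1}\ee^{-\theta tk}$ converges, \eqref{eq_dense} shows that this
case also has probability at most $m(Cr/n)^r$. \qed

\subsection{Proof of Proposition~\ref{pr_sharp}}

By Lemma~\ref{le_dense} and \eqref{eq_sum}, a random cover of large degree $n'$
has a $(\rho+\epsilon)$-tangle of width at most $\delta n'$ with probability at
most $Cm(n')^{-\theta/2}\le1/2$. Take $n'=\lceil s/\delta\rceil$. If $C_B$ is
large, then $n'$ is large and at most $n/2$.

With probability $\binom n{n'}^{-\#E_B}$, every $\sigma(e)$ preserves $[n']$.
Given this, $G$ is the disjoint union of independent random covers of degrees
$n'$ and $n-n'$. Then $\lambda_1(B)>x+\epsilon$ is a new eigenvalue, while with
probability at least $1/4$ neither part has an $x$-tangle of width at most $s$.
Finally $\frac14\binom n{n'}^{-\#E_B}\ge(s/n)^{C_Bs}$ for large $C_B$. \qed

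\section{Upper and Lower Bounds from Packings}\label{se_match}

Here we prove Theorem~\ref{th_match}. In this section
$\theta=\theta(d,\epsilon/2)$ is the constant of Lemma~\ref{le_dense}.

\subsection{The Upper Bound}

Theorem~\ref{th_main}, with $x+\epsilon/2$ and $\epsilon/2$ in place of $x$ and
$\epsilon$, gives
$$
\Prob[\rnew(G)>x+\epsilon]\le2\Prob[\Tangled(x+\epsilon/2,s_0)] .
$$
Call a $2$-linked set {\em $r$-relevant} if it has size at most $r/\theta$ and
some occurring $x$-tangle of order at most $r$ lies over it. By
Lemma~\ref{le_dense}, the event on the right implies $\Dense(W,s_0,r)$ for some
$r\in\naturals$ and some $r$-relevant $W$.

A maximal disjoint family of $r$-relevant sets has at most $N_r(x)$ members, and
every $r$-relevant set meets its union. So by \eqref{eq_linked} there are at
most $C^rN_r(x)$ such sets. By Lemma~\ref{le_first} each contributes at most
$C_0^{s_0r/\theta}(s_0/n)^r$. The total is at most $\sum_rN_r(x)(C/n)^r$, which is
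at most $\sup_rN_r(x)(2C/n)^r$.

\subsection{The Lower Bound}

Fix an even $J\ge4d/\epsilon$ and let $s_1=\lceil dJ/\theta\rceil$. Let $S_0$ be an occurring
$(x+\epsilon)$-tangle of order at most $r$, with image $W_0\subset V_B$. We claim
that, with probability at least $(Cn)^{-r}$, the graph $G$ has an
$(x+\epsilon/4)$-tangle of width at most $s_1$ over $W_0$.

Lemma~\ref{le_dense} gives $W\subset W_0$, an integer $t$ with
$\theta t(\#W)\le r$, and an $(x+\epsilon/2)$-tangle $S\subset S_0$ over $W$, of
width at most $t$ and order at most $r$. If $t\le s_1$, the claim follows from
Lemma~\ref{le_second}, since $\#V_S\le r/\theta$. If $t>s_1$, then
$dJ(\#W)\le r$, and $\lambda_1(B[W])>x+\epsilon/2$ by \eqref{eq_push}; so the
claim follows from Lemma~\ref{le_plant}.

These events are independent for disjoint sets $W_0$. Hence at least one of
them holds with probability at least
$\frac12\min\bigl(1,N_r(x+\epsilon)(Cn)^{-r}\bigr)$. For $n>4ds_1/\epsilon$,
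each of them implies $\rnew(G)>x$, by \eqref{eq_converse}. \qed

\section{Base Graphs of Large Girth}\label{se_girth}

Here we prove Theorem~\ref{th_girth}. By hypothesis, every $W$ with
$\lambda_1(B[W])>x$ has at least $r$ vertices.

\subsection{Covers of Large Degree}

With the constants of Section~\ref{se_proof}, Lemma~\ref{le_cover} and
\eqref{eq_sum} give
$$
\Prob[\rnew(G)>x+\epsilon]\le m\sum_{k\ge r}\bigl(D^{4k}\ee^{-c_1nk}+Cn^{-\theta k/2}\bigr)
\le m\,n^{-\theta r/4}
$$
for all $n\ge n_1=n_1(d,\epsilon)$. This part does not use the girth.

\subsection{Covers of Bounded Degree}

Now let $2\le n<n_1$. There are too many $2$-linked sets for a direct union
bound, so we describe $W$ approximately by a sparse subset. Let $\eta$ be as in
Proposition~\ref{pr_key}, put $\eta_1=\epsilon\eta/(100d)$, and let
$K_1=K(d,\eta_1)$ be as in Lemma~\ref{le_flat}. Let $c_1'$ be the constant of
Proposition~\ref{pr_key} for $K=n_1K_1$. We take $\ell$ large in terms of all of
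these, and put $Q=\ell^{3/2}$ and $g_0=2\ell+2$.

Suppose $G$ has a new eigenvalue $\lambda$ with $|\lambda|>x+\epsilon$.
Lemma~\ref{le_flat} gives a new vector $f$ over a set $W$, with
$\res_\lambda(f)\le3\eta_1$ and $1/K_1\le\|f_v\|^2\le1$ for $v\in W$. Call
$v\in W$ {\em lonely} if at most $Q$ points of $W$ are within distance $\ell$ of
it. For $y$ over a lonely vertex, \eqref{eq_small} gives
$$
|(\chi_\ell(A_G)f)(y)|\le C\sqrt Q/\ell=C\ell^{-1/4}.
$$
There are at most $n_1K_1\|f\|^2$ such $y$. Also, by the definition of $\chi$,
$$
\|f-\chi_\ell(A_G)f\|\le(3\eta_1/\epsilon+C/\ell)\|f\| .
$$
So for large $\ell$ the part of $f$ over lonely vertices has norm at most
$(4\eta_1/\epsilon)\|f\|$. Removing it leaves a new vector $f'$ over a set $W'$,
with $\|f'\|^2\ge\|f\|^2/2$ and $\res_\lambda(f')\le\eta/2$.

Let $\Gamma$ be a maximal subset of $W'$ with pairwise distances greater than
$2\ell$. The balls of radius $\ell$ about its points are disjoint, and each
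contains more than $Q$ points of $W$. Hence
$$
\#\Gamma\le\#W/Q\le2K_1\|f'\|^2/Q .
$$
Split $W'$ into its maximal $2\ell$-linked subsets $W_i$. Let $f^{(i)}$ and
$\Gamma_i$ be the corresponding parts of $f'$ and $\Gamma$. Each point of $W_i$
is within $2\ell$ of $\Gamma_i$, so $\Gamma_i$ is $6\ell$-linked.

The vectors $(\lambda-A_G)f^{(i)}$ have disjoint supports. So the pieces with
$\res_\lambda(f^{(i)})>\eta$ carry at most a quarter of $\|f'\|^2$. The pieces with
$\#\Gamma_i>4K_1\|f^{(i)}\|^2/Q$ carry at most half of it. Take a piece of neither
kind, and let $k=\#W_i$. Then $f^{(i)}$ is an $(\eta,n_1K_1)$-witness over $W_i$,
and
$$
1\le\#\Gamma_i\le4K_1k/Q .
$$
By \eqref{eq_push} we have $\lambda_1(B[W_i])>x$. Thus
$k\ge k_0=\max(r,Q/(4K_1))$.

Given $k$, there are at most $2mD^{48K_1k/\sqrt\ell}$ choices of $\Gamma_i$, by
\eqref{eq_linked}. For each choice, $W_i$ lies in the $2\ell$-neighbourhood $Y$ of
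$\Gamma_i$, and $\#Y\le D^{2\ell}k$. Proposition~\ref{pr_key}(2) now gives
$$
\Prob[\rnew(G)>x+\epsilon]\le Cm\sum_{k\ge k_0}D^{48K_1k/\sqrt\ell}\,\ee^{-2c_1'k}
\le m\,\ee^{-c_1'r/2}
$$
for large $\ell$, since $c_1'$ does not depend on $\ell$ and
$k_0\ge Q/(4K_1)$. As $n<n_1$, this is at most $m\,n^{-cr}$.

\subsection{The Regular Case}

Let $B$ be $d$-regular of girth $g$, and let $S\subset B$ be connected with
$\lambda_1(S)>2\sqrt{d-1}$. By Lemma~\ref{le_ihara}, $\mu_1(S)\ge\sqrt{d-1}$.
Put $i=\lceil g/2\rceil-1$. The non-backtracking walks of length $i$ from a given
vertex have distinct endpoints. So each row sum of the $i$-th power of the
Hashimoto matrix of $S$ is at most $\#V_S$, and
$$
\#V_S\ge\mu_1(S)^i\ge(d-1)^{(g-2)/4}.
$$
This completes the proof of Theorem~\ref{th_girth}. \qed

\end{document}
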